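\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\specm}{\mathcal{S}_{\mathrm{mean}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The mean actions of a disk map fill an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, finite-dimensional proof of a theorem of Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin: the mean actions of an area-preserving diffeomorphism of the closed disk are dense in some segment of positive length, at an explicit rate, unless the map is periodic or a pseudo-rotation. The proof uses one generating function and its gradient trajectories. It also shows that the closure of the whole mean action spectrum is an interval, which answers a question of Hutchings for the disk.
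\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\D\subset\C$ be the closed unit disk and let $\lambda=r^2d\vartheta/2\pi$, so that $d\lambda$ has total area one. By an \emph{isotopy} we mean a smooth path $\phi_t$, $t\in[0,1]$, of area-preserving diffeomorphisms of $\D$ with $\phi_0=\id$, and we write $\phi=\phi_1$. Its \emph{action function} $a_{\phi_t}:\D\to\R$ is determined by
\[
da_{\phi_t}=\phi^*\lambda-\lambda,\qquad a_{\phi_t}(z)=\int_{t\mapsto\phi_t(z)}\lambda\quad\text{for } z\in\partial\D .
\]
The \emph{mean action} $a^\infty_{\phi_t}(x)$ of a periodic point $x$ is the average of $a_{\phi_t}$ over the orbit of $x$. These numbers form the \emph{mean action spectrum} $\specm(\phi_t)$. The isotopy also selects a lift of $\phi|_{\partial\D}$ to $\R$, and we denote the rotation number of this lift by $\rho(\phi_t)\in\R$.

The following is the disk case of a question of Hutchings; see \cite[\S1.3]{Hut} for its formulation in terms of Reeb orbits and \cite[Question 1.1]{ACPS} for surface maps.

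\begin{question}\label{q:H}
Is the closure of $\specm(\phi_t)$ always an interval?
\end{question}

Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin \cite{ACPS} proved that this closure contains a segment of positive length, except for maps of the following two kinds.

\begin{definition}
We call $\phi$ a \emph{pseudo-rotation} if it has exactly one periodic orbit, and \emph{periodic} if some positive iterate of $\phi$ is the identity.
\end{definition}

We reprove their result by elementary means, and the argument settles Question \ref{q:H}.

\begin{theorem}\label{thm:interval}
For every isotopy $\phi_t$, the closure of $\specm(\phi_t)$ is a compact interval containing $\rho(\phi_t)$. It reduces to a point if and only if $\phi$ is periodic or a pseudo-rotation.
\end{theorem}

The quantitative form of the result is as follows.

\begin{theorem}\label{thm:main}
Let $\phi_t$ be an isotopy such that $\phi$ is neither periodic nor a pseudo-rotation. There are a segment $[a,b]$ of positive length and an integer $k\geq1$ with the following property. For every integer $s\geq1$ and every $[c,d]\subset[a,b]$ with
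\[
d-c\geq\frac{2}{k2^s},
\]
the map $\phi$ has a periodic point $x_s$ of minimal period $k2^s$ with $a^\infty_{\phi_t}(x_s)\in[c,d]$.
\end{theorem}

This contains the main theorem of \cite{ACPS}, Theorem 1.4 there, which has the constant $3$ in place of $2$, concerns large $s$, and does not assert that the period is minimal.

The proof in \cite{ACPS} distinguishes several cases. It draws on filtered Floer homology and its Smith inequality, extensions of the map beyond the boundary, the Herman--Yoccoz theorem, Katok's horseshoes and the Franks--Handel theory of entropy zero maps. None of these is needed here. Our key step is Proposition \ref{prop:gap}: \emph{between the action of an interior fixed point and the boundary rotation number, the actions of fixed points leave no gap longer than the area of the disk}. To prove it, we blow up the fixed point and encode the resulting annulus map in a function $S$. The fixed points that wind $j$ times around the annulus are critical points of $S+jp$, where $p=r^2\in[0,1]$. We follow an ascending trajectory while lowering $j$ one unit at a time. Each such step loses at most $1$, and waiting between steps raises the value to the next critical level. So the trajectory cannot descend across a long gap.

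Gradient trajectories of the same function also show that if all mean actions equal $\rho(\phi_t)$, then $\phi$ is periodic or a pseudo-rotation. Beyond calculus and basic facts on rotation numbers, we use only the Schauder--Tychonoff theorem, the degree of a planar vector field, and Brouwer's classical theorem on plane homeomorphisms.

Among earlier results, those closest to ours after \cite{ACPS} are the following. Bramham and Pirnapasov \cite{BP} showed that $\rho(\phi_t)$ lies in the closure of the mean action spectrum, and Proposition \ref{prop:rational} below can also be extracted from their work. Deng and Xia \cite{DX} blow up a periodic point to show that two different mean actions force infinitely many periodic orbits, without locating the actions of these orbits. The autonomous and monotone twist cases of Question \ref{q:H} are discussed in the introduction of \cite{ACPS}.

Most of our tools are old. The function $S$ is Chaperon's ``broken geodesics'' function \cite{Cha}, and Le Calvez \cite{LeC} has used gradient flows of such functions to study the action of pseudo-rotations. Doubling an annulus to obtain a torus is Arnold's idea \cite[Appendix 9]{Arn}, and the use of bounded gradient trajectories goes back to Conley and Zehnder \cite{CZ}. That a single critical value forces a map to be the identity is the principle behind the non-degeneracy theorems of Viterbo \cite{Vit} and Schwarz \cite{Sch}. Working with non-autonomous trajectories in place of homology is in the spirit of Abbondandolo, Haug and Schlenk \cite{AHS}, and the projected gradient in \S\ref{sec:constrained} is standard in constrained optimization. What appears to be new is the gap estimate and its proof.

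\section*{AI disclosure}
This paper was written by an AI system.

\section{Preliminaries}

\subsection{Properties of the action}
We compose and invert isotopies pointwise in $t$. On $\partial\D=\R/\Z$ the action function is the displacement of the lifted boundary map. Hence it depends only on the time-one map and on this lift, and
\begin{equation}\label{eq:cocycle}
a_{\psi_t\circ\phi_t}=a_{\psi_t}\circ\phi+a_{\phi_t}.
\end{equation}
It follows that periodic points on $\partial\D$ have mean action $\rho(\phi_t)$. It also follows that passing from $\phi_t$ to $\phi_t^n$, $n\in\Z\setminus\{0\}$, multiplies all mean actions by $n$, as it does the rotation number.

We call an isotopy $\psi_t$ \emph{centered} if $\psi_t(0)=0$ for all $t$. The next lemma allows us to center an isotopy at any interior fixed point.

\begin{lemma}\label{lem:center}
Let $\psi_t$ be an isotopy and $x$ an interior fixed point of $\psi$. There are an area-preserving diffeomorphism $\kappa$ with $\kappa(0)=x$ and a centered isotopy $\psi'_t$ ending at $\kappa^{-1}\psi\kappa$, such that $\rho(\psi'_t)=\rho(\psi_t)$ and $a^\infty_{\psi'_t}(z)=a^\infty_{\psi_t}(\kappa(z))$ for all periodic points $z$ of $\psi'$.
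\end{lemma}

\begin{proof}
Choose a closed disk $B$ about $0$, inside the interior of $\D$, that contains the loop $\psi_t(x)$. Fix a cut-off function equal to $1$ near $B$ and to $0$ near $\partial\D$. For $w\in B$, multiply it by the linear Hamiltonian that generates the translation by $w$, and let $\kappa_w$ be the time-one map of the product. Then $\kappa_w$ depends smoothly on $w$, is the identity near $\partial\D$, and sends $0$ to $w$.

Put $\kappa=\kappa_x$ and $\psi'_t=\kappa_{\psi_t(x)}^{-1}\circ\psi_t\circ\kappa$. This isotopy is centered and agrees with $\psi_t$ on $\partial\D$. Applying \eqref{eq:cocycle} to $\kappa\psi'=\psi\kappa$ gives $a_{\psi'_t}-a_{\psi_t}\circ\kappa=a_\kappa-a_\kappa\circ\psi'$, where $a_\kappa$ is the action function of the flow defining $\kappa$. The right side sums to zero over every periodic orbit.
\end{proof}

\subsection{Blowing up the origin}\label{sec:blowup}
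Let $\psi_t$ be a centered isotopy, and define $\Pi:\R\times[0,1]\to\D$ by $\Pi(q,p)=\sqrt p\,e^{2\pi iq}$, so that $\Pi^*\lambda=p\,dq$. For a unit vector $e$ we have
\begin{equation}\label{eq:hadamard}
\psi_t(re)=r\,w_t(r,e),\qquad w_t(r,e)=\int_0^1D\psi_t(\sigma re)\,e\,d\sigma ,
\end{equation}
and $w_t$ is smooth and nowhere zero, also at $r=0$. Therefore $\psi_t$ lifts to a path of homeomorphisms of the closed strip, starting at the identity. Its endpoint
\[
f(q,p)=(Q(q,p),P(q,p))
\]
commutes with $q\mapsto q+1$, preserves both boundary lines, and is smooth for $p>0$. On the line $p=0$ it lifts the action of $D\psi(0)$ on rays. We set
\[
\tau=Q-q,\qquad A=a_{\psi_t}\circ\Pi,\qquad \alpha=a_{\psi_t}(0).
\]
The functions $\tau$ and $A$ are continuous and $1$-periodic in $q$, and
\begin{equation}\label{eq:A}
dA=P\,dQ-p\,dq\ \text{ for } p>0,\qquad A(q,0)=\alpha,\qquad A(q,1)=\tau(q,1).
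\end{equation}
If $P=p$ and $\tau\in\Z$ at $(q,p)$, then $\Pi(q,p)$ is a fixed point of $\psi$. For $p>0$ the converse holds, and we call the integer $\tau(q,p)$ the \emph{winding number} of the fixed point.

Let $\rho_0$ and $\rho_1=\rho(\psi_t)$ be the rotation numbers of $f$ on the lines $p=0$ and $p=1$. Both lie in $[\min\tau,\max\tau]$. Since $f$ is increasing on these lines, for every $q\in\R$ and $j\in\Z$ we have
\begin{equation}\label{eq:rot}
\tau(q,0)\geq j\ \Longrightarrow\ \rho_0\geq j,\qquad\quad \tau(q,1)\leq j\ \Longrightarrow\ \rho_1\leq j .
\end{equation}
Replacing $\psi_t$ by $\psi_t^{-1}$ changes the signs of $\rho_0$ and $\rho_1$, and of the actions and winding numbers of all fixed points.

\subsection{A generating function}
We keep the notation of \S\ref{sec:blowup}.

\begin{lemma}\label{lem:gen}
For some $m\geq1$ there is a $C^1$ function
\[
S(q,p,u,v)=\langle u,v\rangle+N(q,p,u,v)\quad\text{on }\ \R\times\R\times\R^{m-1}\times\R^{m-1}
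\]
with the following properties.
\begin{enumerate}
\item The gradient of $N$ is bounded, $S$ is $1$-periodic in $q$, and
\[
S(q,p+2,u,v)=S(q,p,u,v)-2\alpha,\qquad S(q,-p,u,-v)=2\alpha-S(q,p,u,v).
\]
\item At every point where $0\leq p\leq1$ and $\partial_qS$, $\partial_uS$, $\partial_vS$ vanish,
\[
P(q,p)=p,\qquad \partial_pS=-\tau(q,p),\qquad S=A(q,p)-p\,\tau(q,p).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Step 1. Suppose first that $\|D\psi-I\|<1/3$ on $\D$. By \eqref{eq:hadamard},
\[
\partial_r|\psi(re)|^2=2r\langle w_1(r,e),D\psi(re)e\rangle>0\quad\text{for } r>0,
\]
because both vectors lie within $1/3$ of $e$. Thus $\partial_pP>0$ for $p>0$, and $(q,p)\mapsto(q,P)$ is a homeomorphism of the strip and a diffeomorphism of its interior. Define a continuous function on the strip, $1$-periodic in $q$, by
\begin{equation}\label{eq:h}
h(q,P)=P\,(Q-q)-A(q,p).
\end{equation}
By \eqref{eq:A} we have $h(q,0)=-\alpha$ and $h(q,1)=0$, and in the interior
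\[
dh=(Q-q)\,dP+(p-P)\,dq .
\]
Both coefficients are continuous on the closed strip, and the second vanishes on its boundary. So $h$ extends by odd reflection in the two boundary lines to a $C^1$ function on $\R^2$, which has bounded gradient and satisfies
\begin{equation}\label{eq:reflect}
h(q,-P)=-2\alpha-h(q,P),\qquad h(q,P+2)=h(q,P)+2\alpha .
\end{equation}
The formula for $dh$ says that
\begin{equation}\label{eq:generates}
P\in[0,1],\ \ p=P+\partial_qh(q,P)\quad\Longrightarrow\quad p\in[0,1],\ \ f(q,p)=(q+\partial_Ph(q,P),P).
\end{equation}

Step 2. In general, choose $m$ so large that Step 1 applies to each of the centered isotopies $t\mapsto\psi_{(i-1+t)/m}\circ\psi_{(i-1)/m}^{-1}$, $1\leq i\leq m$. Denote the associated objects by $f_i,A_i,\alpha_i,h_i$. Then $f=f_m\circ\dots\circ f_1$, and \eqref{eq:cocycle} gives
\[
A=\sum_{i=1}^mA_i\circ f_{i-1}\circ\dots\circ f_1,\qquad \alpha=\sum_{i=1}^m\alpha_i .
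\]
Given $(q,p,u,v)$, put $q_0=q_m=q$ and $p_0=p_m=p$, and put $q_i=q_{i-1}+u_i$ and $p_i=p+v_i$ for $0<i<m$. Define
\[
S=\sum_{i=1}^m\big(p_i(q_i-q_{i-1})-h_i(q_{i-1},p_i)\big).
\]
The terms $p_i(q_i-q_{i-1})$ add up to $\langle u,v\rangle$, so (1) follows from Step 1 and \eqref{eq:reflect}.

For (2) we use $q_0,\dots,q_{m-1},p_1,\dots,p_m$ as linear coordinates. For $1\leq i\leq m$,
\[
\frac{\partial S}{\partial q_{i-1}}=p_{i-1}-p_i-\partial_qh_i(q_{i-1},p_i),\qquad
\epsilon_i:=\frac{\partial S}{\partial p_i}=q_i-q_{i-1}-\partial_Ph_i(q_{i-1},p_i).
\]
The hypothesis says that $dS=\partial_pS\,dp_m$. Hence all $\partial S/\partial q_{i-1}$ vanish, $\epsilon_i=0$ for $i<m$, and $\epsilon_m=\partial_pS$. Starting from $p_m\in[0,1]$ and descending in $i$, we obtain from \eqref{eq:generates} that
\[
p_{i-1}\in[0,1],\qquad f_i(q_{i-1},p_{i-1})=(q_i-\epsilon_i,p_i).
\]
Thus $f(q,p)=(q-\epsilon_m,p)$, which gives the first two identities. By \eqref{eq:h}, the $i$-th term of $S$ equals $A_i(q_{i-1},p_{i-1})+p_i\epsilon_i$. Summing over $i$ gives the third.
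\end{proof}

\subsection{Bounded trajectories}
The Schauder--Tychonoff theorem \cite{Tyc} states that a continuous self-map of a non-empty compact convex subset of a locally convex space has a fixed point. The following consequence is classical.

\begin{lemma}\label{lem:ode}
Let $L$ be a symmetric $n\times n$ matrix with eigenvalues in $\{0,1,-1\}$, let $F:\R\times\R^n\to\R^n$ be continuous with $|F|\leq M$, and let $b\in\ker L$. Then the equation $y'=Ly+F(s,y)$ has a solution $y:\R\to\R^n$ such that the component of $y(0)$ in $\ker L$ is $b$, and the component of $y(s)$ orthogonal to $\ker L$ has norm at most $\sqrt n\,M$ for all $s$.
\end{lemma}

\begin{proof}
Work in an orthonormal basis of eigenvectors. For a continuous path $y$, let $\Gamma y$ be the path whose $i$-th coordinate at time $s$ is
\[
b_i+\int_0^sF_i(t,y(t))\,dt,\qquad \int_{-\infty}^se^{t-s}F_i(t,y(t))\,dt,\qquad\text{or}\quad -\int_s^\infty e^{s-t}F_i(t,y(t))\,dt,
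\]
according as the $i$-th eigenvalue is $0$, $-1$ or $1$. The last two expressions are bounded by $M$. Every coordinate of $\Gamma y$ is $2M$-Lipschitz and is bounded by $|b|+M$ at $s=0$. By the Arzel\`a--Ascoli theorem, the paths with these two properties form a compact convex set in the topology of locally uniform convergence. The map $\Gamma$ is continuous on this set by dominated convergence, and a fixed point of $\Gamma$ is the required solution.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $G$ and $W\geq0$ be continuous functions on a compact metric space. Let $y$ be a path in this space, defined on a half-line, with $(G\circ y)'=W\circ y$. Then at the infinite end of the half-line, $y$ accumulates at a zero $y_*$ of $W$, and $G(y(s))\to G(y_*)$.
\end{lemma}

\begin{proof}
The function $G\circ y$ is monotone and bounded. So it converges, and its derivative tends to zero along some sequence $s_n$ going to the infinite end. Take a limit point of $y(s_n)$.
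\end{proof}

\section{Proof of the main theorem}
We first prove the gap estimate. We then treat the maps all of whose mean actions equal the boundary rotation number, separating the rational and irrational cases. Whenever a centered isotopy $\psi_t$ is given, we use the notation of \S\ref{sec:blowup}, take $S$ from Lemma \ref{lem:gen}, and put
\[
S_\theta=S+\theta p,\qquad \theta\in\R .
\]

\subsection{A constrained gradient equation}\label{sec:constrained}
Fix a centered isotopy $\psi_t$ and let $\chi(x)=\min\{1,\max\{0,x\}\}$. In the coordinates $(q,p,u,v)$, define a continuous vector field and a continuous function by
\[
V_\theta=\big(\partial_qS,\ \chi(p+\partial_pS_\theta)-p,\ \partial_uS,\ \partial_vS\big),\qquad W_\theta=dS_\theta(V_\theta).
\]
Thus $V_\theta$ is the gradient of $S_\theta$, modified so as to keep $p$ in $[0,1]$. We call a point $y$ of
\[
X=\R/\Z\times[0,1]\times\R^{m-1}\times\R^{m-1}
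\]
\emph{stationary} for $S_\theta$ if $W_\theta(y)=0$.

\begin{lemma}\label{lem:stationary}
We have $W_\theta\geq0$ on $X$. If $j\in\Z$ and $y=(q,p,u,v)$ is stationary for $S_j$, then one of the following holds:
\begin{enumerate}
\item[(a)] $0<p<1$, and $\Pi(q,p)$ is a fixed point with winding number $j$ and action $S_j(y)$;
\item[(b)] $p=0$, $j\leq\rho_0$ and $S_j(y)=\alpha$;
\item[(c)] $p=1$, $j\geq\rho_1$ and $S_j(y)=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\sigma=\partial_pS_\theta$ we have
\[
W_\theta=|\partial_qS|^2+|\partial_uS|^2+|\partial_vS|^2+\sigma\big(\chi(p+\sigma)-p\big).
\]
For $p\in[0,1]$ the last term is non-negative. It vanishes exactly when $\sigma=0$, or $p=0$ and $\sigma\leq0$, or $p=1$ and $\sigma\geq0$. At a stationary point of $S_j$, Lemma \ref{lem:gen}(2) applies and gives
\[
P=p,\qquad \sigma=j-\tau,\qquad S_j=A+p\,(j-\tau).
\]
If $0<p<1$, then $\tau=j$ and (a) holds. If $p=0$ then $\tau\geq j$, and if $p=1$ then $\tau\leq j$. In these cases (b) and (c) follow from \eqref{eq:A} and \eqref{eq:rot}.
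\end{proof}

\begin{lemma}\label{lem:trajectory}
There is a compact set $K\subset X$ with the following property. Let $\theta:\R\to\R$ be smooth and equal to constants $\theta_\pm$ near $\pm\infty$. Then there is a $C^1$ path $y:\R\to K$ whose $p$-coordinate satisfies $p'\geq-p$, and along which $E(s)=S_{\theta(s)}(y(s))$ satisfies
\begin{equation}\label{eq:energy}
E'(s)=W_{\theta(s)}(y(s))+\theta'(s)\,p(s).
\end{equation}
As $s\to\pm\infty$, the path accumulates at a stationary point $y_\pm$ of $S_{\theta_\pm}$, and $E(s)\to S_{\theta_\pm}(y_\pm)$.
\end{lemma}

\begin{proof}
The equation $y'=V_{\theta(s)}(y)$ has the form treated in Lemma \ref{lem:ode}, with
\[
L(q,p,u,v)=(0,-p,v,u),\qquad F=\big(\partial_qN,\ \chi(p+\partial_pS_{\theta(s)}),\ \partial_uN,\ \partial_vN\big).
\]
The bound on $F$ is independent of the function $\theta$. So there is a solution with $(p,u,v)$ bounded independently of $\theta$. The coordinate $p$ is a bounded solution of $p'=-p+\chi(\cdots)$. Hence $p'\geq-p$ and
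\[
p(s)=\int_{-\infty}^se^{t-s}\chi(\cdots)\,dt\in[0,1].
\]
This provides $K$. Formula \eqref{eq:energy} is the chain rule, and the last assertion is Lemma \ref{lem:limit}.
\end{proof}

\subsection{Gaps in the action spectrum}

\begin{proposition}\label{prop:gap}
Let $\psi_t$ be a centered isotopy and let $\Lambda\subset\Z$ be a residue class modulo $\ell\geq1$. Every closed interval of length $\ell$ lying strictly between $\alpha$ and $\rho_1$ contains the action of a fixed point $z\neq0$ of $\psi$ whose winding number belongs to $\Lambda$.
\end{proposition}

\begin{proof}
After replacing $\psi_t$ by $\psi_t^{-1}$ and $\Lambda$ by $-\Lambda$ if necessary, we may write the interval as $[c,c+\ell]$ with $\alpha<c<c+\ell<\rho_1$. Suppose that it contains no such action. By Lemma \ref{lem:stationary}, for $j\in\Lambda$ the function $S_j$ has no stationary point with value in $[c,c+\ell]$. Indeed, case (a) is excluded by assumption, case (b) gives the value $\alpha<c$, and case (c) gives a value $j\geq\rho_1>c+\ell$.

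Choose $j_-,j_+\in\Lambda$ with $j_-<\min\tau$ and $j_+>\max\tau$. By compactness there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
W_j\geq\delta\quad\text{on}\quad K\cap\{c\leq S_j\leq c+\ell\},\qquad\text{for all } j\in\Lambda\cap[j_-,j_+].
\end{equation}
Let $\theta$ be a smooth non-increasing function which equals $j_+$ near $-\infty$, equals $j_-$ near $+\infty$, and takes each intermediate value $j\in\Lambda$ on an interval of length greater than $\ell/\delta$. We call the intervals $\theta^{-1}(j)$, $j\in\Lambda\cap[j_-,j_+]$, \emph{plateaus}. Let $y$ and $E$ be given by Lemma \ref{lem:trajectory}. Only case (c) of Lemma \ref{lem:stationary} can occur for $j_+$, and only case (b) for $j_-$. Therefore
\[
E(-\infty)=j_+>c+\ell,\qquad E(+\infty)=\alpha<c .
\]

By \eqref{eq:energy}, $E$ is non-decreasing on each plateau. In particular $E\geq c+\ell$ at the end of the first one. Suppose that $E\geq c+\ell$ at the end of some plateau. Since $\theta'\leq0$ and $p\leq1$, we have $E'\geq\theta'$, so $E\geq c$ at the beginning of the next plateau. On that plateau, \eqref{eq:delta} gives $E'\geq\delta$ for as long as $E\leq c+\ell$. The plateau is longer than $\ell/\delta$, so $E$ returns to a value at least $c+\ell$ and stays there until the plateau ends. By induction $E(+\infty)\geq c+\ell$, a contradiction.
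\end{proof}

\subsection{Rational rotation number}
Brouwer's theorem states that an orientation-preserving homeomorphism of the plane with a non-wandering point has a fixed point \cite{Bro,Fat}. Together with Poincar\'e recurrence, it shows that the time-one map of every isotopy of $\D$ has an interior fixed point.

\begin{proposition}\label{prop:rational}
If $\rho=\rho(\phi_t)$ is rational and every periodic point of $\phi$ has mean action $\rho$, then $\phi$ is periodic.
\end{proposition}

\begin{proof}
Choose $n\geq1$ with $j=n\rho\in\Z$, and let $\psi_t$ be obtained by centering $\phi_t^n$ at an interior fixed point. Every fixed point of $\psi$ has action $j$, and in particular $\alpha=j$. By Lemma \ref{lem:gen}(1), the function $S_j$ is $1$-periodic in $q$ and $2$-periodic in $p$, and
\[
S_j(q,-p,u,-v)=2j-S_j(q,p,u,v).
\]
At a critical point of $S_j$ with $0\leq p\leq1$, Lemma \ref{lem:gen}(2) gives $P=p$, $\tau=j$ and $S_j=A$. So $\Pi(q,p)$ is a fixed point and the critical value is $j$. By the symmetries, $j$ is the only critical value of $S_j$.

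Now let $(q_*,p_*)$ be any point of the strip. Apply Lemma \ref{lem:ode} to the unconstrained equation $y'=\nabla S_j(y)$, whose linear part is $L(q,p,u,v)=(0,0,v,u)$. We obtain a solution with $(q(0),p(0))=(q_*,p_*)$ and with $(u,v)$ bounded. It stays in a compact subset of $\R/\Z\times\R/2\Z\times\R^{2m-2}$. By Lemma \ref{lem:limit} with $W=|\nabla S_j|^2$, the non-decreasing function $S_j(y(s))$ tends to $j$ at both ends. It is therefore constant, so $y(0)$ is a critical point and $\Pi(q_*,p_*)$ is fixed by $\psi$. Hence $\psi=\id$ and $\phi^n=\id$.
\end{proof}

\subsection{Irrational rotation number}
We need the following form of the Poincar\'e--Birkhoff theorem.

\begin{lemma}\label{lem:twist}
Let $\psi_t$ be a centered isotopy. If two consecutive integers lie strictly between $\rho_0$ and $\rho_1$, then $\psi$ has two fixed points with different actions.
\end{lemma}

\begin{proof}
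Passing to the inverse if necessary, assume that $\rho_0<j<j+1<\rho_1$ with $j\in\Z$. Apply Lemma \ref{lem:trajectory} to a non-decreasing function $\theta$ with $\theta_-=j$ and $\theta_+=j+1$. Both $y_-$ and $y_+$ fall under case (a) of Lemma \ref{lem:stationary}, so $E(-\infty)$ and $E(+\infty)$ are actions of fixed points. Since $y$ accumulates at $y_-$, we have $p(s_n)>0$ along a sequence $s_n\to-\infty$. The inequality $p'\geq-p$ then gives $p(s)>0$ for all $s$. By \eqref{eq:energy},
\[
E(+\infty)-E(-\infty)\geq\int_\R\theta'(s)\,p(s)\,ds>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:irrational}
If $\rho=\rho(\phi_t)$ is irrational and every periodic point of $\phi$ has mean action $\rho$, then $\phi$ is a pseudo-rotation.
\end{proposition}

\begin{proof}
There are no periodic points on $\partial\D$. Let $n\geq1$, let $x$ be a fixed point of $\phi^n$, and let $\psi_t$ be obtained by centering $\phi_t^n$ at $x$. If $\rho_0\neq\rho_1$, then Lemma \ref{lem:twist} applies to a high iterate of $\psi_t$ and produces two different mean actions. Hence $\rho_0=\rho_1=n\rho$ is irrational. The action of $D\psi(0)$ on rays thus has no periodic point, so the conjugate matrix $D\phi^n(x)$ has no real eigenvalue. In particular $\det(I-D\phi^n(x))>0$.

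Every zero of the vector field $z-\phi^n(z)$ is therefore non-degenerate of index $+1$. On $\partial\D$ this field is homotopic to $z$ through the nowhere vanishing fields $z-t\phi^n(z)$, $0\leq t\leq 1$, so the indices add up to $1$. Thus $\phi^n$ has exactly one fixed point for every $n$, and $\phi$ has exactly one periodic orbit.
\end{proof}

\subsection{End of the proof}
Write $\rho=\rho(\phi_t)$. Let $x$ be a periodic point of $\phi$ with minimal period $k$ and mean action $\mu\neq\rho$. Then $x$ is an interior point, so we can center $\phi^k_t$ at $x$ and obtain $\psi_t$ and $\kappa$ as in Lemma \ref{lem:center}. For every $n\geq1$ the isotopy $\psi_t^n$ is centered and has $\alpha=nk\mu$ and $\rho_1=nk\rho$. Proposition \ref{prop:gap} for $\psi_t^n$ therefore reads as follows.

\begin{itemize}
\item[$(*)$] Let $\Lambda$ be a residue class modulo $\ell$. Every closed interval of length $\ell/(nk)$ strictly between $\mu$ and $\rho$ contains $a^\infty_{\phi_t}(\kappa(z))$ for some fixed point $z\neq0$ of $\psi^n$ whose winding number under $\psi_t^n$ lies in $\Lambda$.
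\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:interval}]
The set $\specm(\phi_t)$ is non-empty because $\phi$ has a fixed point, and bounded because $a_{\phi_t}$ is bounded. Taking $\ell=1$ and $n\to\infty$ in $(*)$, we see that its closure contains the segment from any mean action to $\rho$. So the closure is a compact interval containing $\rho$. If this interval is a point, then all mean actions equal $\rho$, and Propositions \ref{prop:rational} and \ref{prop:irrational} show that $\phi$ is periodic or a pseudo-rotation. Conversely, a pseudo-rotation has only one mean action. So does a periodic map, since $\phi^n=\id$ makes $a_{\phi_t^n}$ constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:rational} and \ref{prop:irrational}, there are periodic points with mean action different from $\rho$. Among them choose $x$ so that the odd part of its minimal period $k$ is as small as possible. Let $\mu$ be the mean action of $x$, and let $[a,b]$ be any segment of positive length strictly between $\mu$ and $\rho$.

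Let $s\geq1$ and let $[c,d]\subset[a,b]$ satisfy $d-c\geq2/(k2^s)$. Apply $(*)$ with $n=2^s$, with $\ell=2$, and with $\Lambda$ the odd integers. We obtain a fixed point $z$ of $\psi^{2^s}$ with odd winding number such that $x_s=\kappa(z)$ has mean action in $[c,d]$.

It remains to find the minimal period $k'$ of $x_s$. If $z$ were fixed by $\psi^{2^{s-1}}$, then its winding number under $\psi_t^{2^s}$ would be even. So $x_s$ has minimal period $2^s$ under $\phi^k$, that is, $k'/\gcd(k',k)=2^s$. Since $s\geq1$, the power of $2$ in $k'$ is $2^s$ times that in $k$, and the odd part of $k'$ divides that of $k$. The mean action of $x_s$ differs from $\rho$, so the two odd parts are equal by the choice of $x$. Hence $k'=k2^s$.
\end{proof}

\end{document}
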